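\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{label=(\roman*),topsep=0.5ex,itemsep=0.3ex}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
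\newcommand{\si}{\sigma}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\id}{\mathord{\mathrm{id}}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Bt}{\widetilde{B}}
\newcommand{\Ct}{\widetilde{C}}
\newcommand{\Nt}{\widetilde{N}}
\newcommand{\Ah}{\widehat{A}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf Superrigidity of II$_1$ factors up to W$^*$-correlation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
W$^*$-correlation, also known as von Neumann equivalence, is the counterpart for II$_1$ factors of measure equivalence of groups. We prove that this very coarse relation can be as fine as stable isomorphism: every separable II$_1$ factor embeds into a II$_1$ factor $M$ such that the only II$_1$ factors W$^*$-correlated to $M$ are its amplifications. These factors are not W$^*$-correlated to any group von Neumann algebra, nor to any crossed product by an infinite group. We also associate with every separable tracial von Neumann algebra $N$ a II$_1$ factor whose W$^*$-correlation class determines $N$ up to isomorphism.
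\end{abstract}

\section{Introduction and main results}

The sharpest theorems of measured group theory describe a measure equivalence class completely. A group that is measure equivalent to a lattice in a higher rank simple Lie group is virtually such a lattice \cite{Fur99}. A group that is measure equivalent to a nonexceptional mapping class group is virtually isomorphic to it \cite{Kid10}. In this paper, we prove theorems of this kind for II$_1$ factors.

The operator algebraic form of measure equivalence was introduced in \cite{IPR19} as \emph{von Neumann equivalence}, and a bimodule version was given in \cite{BV22}. The two notions agree for II$_1$ factors, and we follow \cite{DV25} in calling such factors \emph{W$^*$-correlated}. A W$^*$-correlation between $M$ and $N$ is given by a \emph{$P$-equivalence}. This is an embedding of $M$ into an amplification of $P \ovt N$ that has finite index relative to an auxiliary tracial von Neumann algebra $P$ (see Section \ref{sec.P}). The case $P = \C$ is virtual isomorphism. Since $P$ is arbitrary, W$^*$-correlation is far coarser. Measure equivalent groups have W$^*$-correlated von Neumann algebras, a $2$-cocycle twist never changes the class of a group von Neumann algebra, and all diffuse amenable algebras lie in a single class (see \cite[Section 4]{DV25}). By the recent isomorphism of the free group factors \cite{OAI26}, not even the finiteness of the first $\ell^2$-Betti number of a group is preserved.

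On the side of rigidity, amenability, the Haagerup property and property (T) are invariants \cite{IPR19,BV22}. Drimbe and Vaes \cite{DV25} proved rigidity theorems for tensor products and graph products, and used them to exhibit uncountably many classes, all represented by group factors. These results leave two basic questions untouched. Can one determine all II$_1$ factors in the class of a given nonamenable II$_1$ factor? And does every class contain a group von Neumann algebra? We answer both.

\begin{letterthm}[See Theorem \ref{thm.super}]\label{thm.A}
Every separable II$_1$ factor embeds into a separable II$_1$ factor $M$ with the following properties.
\begin{enumerate}
\item For every tracial von Neumann algebra $P$, every $P$-equivalence between $M$ and itself is trivial: it is isomorphic to the one given by $x \mapsto p \ot x$, for some projection $p \in M_n(\C) \ot P$.
\item A II$_1$ factor is W$^*$-correlated to $M$ if and only if it is isomorphic to the amplification $M^t$ for some, necessarily unique, $t > 0$.
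\end{enumerate}
\end{letterthm}

For $P = \C$, property (i) says that $M$ has no nontrivial finite index bimodules. The first such factors were found in \cite{Vae09}. That every II$_1$ factor embeds into one with trivial fundamental group and no outer automorphisms was shown in \cite{CDI23}. For general $P$, property (i) has no counterpart among groups: however rigid an infinite group $\Lambda$ is, the comultiplication of $L(\Lambda)$ is a nontrivial $L(\Lambda)$-equivalence. This leads to the following consequence.

\begin{lettercor}[See Corollary \ref{cor.nongroup}]\label{cor.B}
The II$_1$ factors $M$ in Theorem \ref{thm.A} are not W$^*$-correlated to any group von Neumann algebra. More generally, they are not W$^*$-correlated to any cocycle crossed product $N_0 \rtimes \Lambda$ of a tracial von Neumann algebra by an infinite group.
\end{lettercor}

The known results in this direction concern isomorphism. Connes \cite{Con75} found II$_1$ factors that are not group factors, Ioana \cite{Ioa11} found II$_1$ factors that are not twisted group factors, and Fern\'andez Quero, Ioana and Tan \cite{FIT26} found II$_1$ factors without nontrivial crossed product decompositions.

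Our third result says that classifying II$_1$ factors up to W$^*$-correlation is no easier than classifying all tracial von Neumann algebras up to isomorphism.

\begin{letterthm}[See Theorem \ref{thm.functor}]\label{thm.C}
There is a functorial construction that associates with every separable tracial von Neumann algebra $(N,\tau)$ a II$_1$ factor $\cM(N) \supset N$, such that the following are equivalent.
\begin{enumerate}
\item $\cM(N)$ and $\cM(\Nt)$ are W$^*$-correlated.
\item $\cM(N)$ and $\cM(\Nt)$ are isomorphic.
\item There is a trace preserving isomorphism $N \cong \Nt$.
\end{enumerate}
\end{letterthm}

Theorem \ref{thm.C} should be compared with the augmentation functor of \cite{PV22}, which encodes groups by II$_1$ factors up to embeddings, and with the graph products of \cite{HI25}, whose isomorphism class remembers arbitrary vertex II$_1$ factors.

The difficulty in all three results is that $P$ is unknown. Deformation/rigidity methods locate subalgebras \emph{relative to} $P$, while we have to show that $P$ plays no role at all. To do this, we take a hyperbolic group $\Gamma$ with property (T) and put $A = L(\Gamma)$ and $Q = A \ovt A \ovt A$. Inside $Q$, we consider the subfactor generated by the unitaries $\rho(g) \ot \lambda_g \ot \lambda_g$, where $g$ runs through a free subgroup $G < \Gamma$ and $\rho : G \to \cU(A)$ has \emph{dense image}. If a $P$-embedding of $Q$ into itself respects this subfactor, the images in $P \ovt A$ of all unitaries of $A$ have a Schmidt coefficient that is bounded away from zero. Since this holds on the entire unitary group, it can be differentiated, and the resulting linear identity removes $P$ (Proposition \ref{prop.schmidt}). By property (T), only countably many embeddings remain, and a generic choice of $\rho$ excludes all but the trivial one. We finally use amalgamated free products to force every W$^*$-correlation to respect these subfactors.

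Several ingredients come from earlier work. The reduction of superrigidity to self-couplings is due to Furman \cite{Fur99}, and rigid amalgams were used for measure equivalence by Kida \cite{Kid11}. Combining property (T), amalgamated free products and a Baire category argument goes back to \cite{IPP08,Vae09}. Our use of a partial flip is inspired by \cite{IM22} and by the height estimates of \cite{IPV13}. The splitting argument in Proposition \ref{prop.split} follows \cite{OP04}, and the basic theory of $P$-embeddings is taken from \cite{DV25}.

\section{Preliminaries}

Groups are countable. Von Neumann algebras have separable predual and, unless we say otherwise, come with a faithful normal tracial state $\tau$. Bimodules are Hilbert bimodules, and $[X]$ is the closed linear span of a set of vectors $X$.

\subsection{Bimodules and intertwining}

We call an $N$-$R$-bimodule $H$ \emph{right finite} if it is finitely generated as a right Hilbert $R$-module. Equivalently, $H = p(\C^n \ot L^2(R))$, with the left action given by a normal unital $*$-homomorphism $\al : N \to p(M_n(\C) \ot R)p$. For any bimodule $H$ and subalgebras $N_0 \subset N$, $R_0 \subset R$, we write $N_0 \prec_H R_0$ if $H$ has a nonzero right finite $N_0$-$R_0$-subbimodule. When $H$ is given by $\al$, this is Popa's relation $\al(N_0) \prec R_0$. We write $\al(N_0) \prec^f R_0$ if it holds after cutting by any nonzero projection in the relative commutant of $\al(N_0)$.

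We use \emph{Popa's criterion} in the following form (see \cite[Section 2]{Pop06} and the proof of \cite[Lemma 2.2]{DV25}). We have $N_0 \not\prec_H R_0$ if and only if there are unitaries $u_m \in N_0$ with $\|L_\xi^* u_m L_\eta\|_2 \to 0$ for all $\xi,\eta$ in a total set of right $R_0$-bounded vectors. Here $L_\xi : L^2(R_0) \to H$ is the multiplication operator. When $H$ is given by $\al$, the condition reads $\|E_{R_0}(x^* \al(u_m) y)\|_2 \to 0$ for $x,y \in \C^n \ot R$. The $u_m$ can be taken in any group of unitaries generating $N_0$, and a single sequence can be used for finitely many subalgebras $R_0$.

\begin{lemma}\label{lem.bimod}
\begin{enumerate}
\item Let $K$ be an $N$-$R_0$-bimodule with $N \not\prec_K R_0$. Then $N \not\prec_{K \ot_{R_0} \cL} R_1$ for every $R_0$-$R_1$-bimodule $\cL$.
\item Let $H$ be a right finite $N$-$R$-bimodule and $K \subset H$ a right finite $N$-$R_0$-subbimodule. Then $[KR]$ is isomorphic to an $N$-$R$-subbimodule of $K \ot_{R_0} L^2(R)$.
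\item Let $N \subset pRp$ and $N \prec R_0$. There are a normal $*$-homomorphism $\theta : N \to M_n(\C) \ot R_0$ and a partial isometry $v \in (M_{1,n}(\C) \ot R)\theta(1)$ such that $xv = v\theta(x)$ for all $x \in N$, such that $vv^*$ is a nonzero central projection of $N' \cap pRp$, and such that the $N$-$R_0$-bimodule given by $\theta$ is contained in a multiple of $pL^2(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $u_m$ as in Popa's criterion. For right bounded $\xi,\eta \in K$, the bounded sequence $y_m = L_\xi^* u_m L_\eta \in R_0$ tends to $0$ strongly. For right bounded $\zeta,\zeta' \in \cL$, we get $\|L_{\xi \ot \zeta}^* u_m L_{\eta \ot \zeta'}\|_2 \leq \|L_\zeta\| \, \|y_m \zeta'\| \to 0$.

(ii) Let $H$ and $K$ be given by $\al$ and $\theta$. The inclusion $K \subset H$ is implemented by a matrix $\eta$ over $L^2(R)$ with $\al(x)\eta = \eta\theta(x)$. Its polar part $v$ satisfies the same relation, and $vv^*$ is the projection onto $[KR]$.

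(iii) Take $\theta$ and $v$ as in (ii), for some $K \neq \{0\}$ in $H = pL^2(R)$. In the finite von Neumann algebra $N' \cap pRp$, there are partial isometries $c_1,\ldots,c_r$ such that $c_k^* c_k \leq vv^*$ and $\sum_k c_k c_k^*$ is a nonzero central projection. Replace $v$ by $(c_1 v,\ldots,c_r v)$ and $\theta$ by its $r$-fold multiple.
\end{proof}

\subsection{\boldmath $P$-embeddings and W$^*$-correlations}\label{sec.P}

The following terminology is from \cite{BV22,DV25}. A \emph{$P$-embedding} of $M$ into $N$ is a right finite $M$-$(P \ovt N)$-bimodule $H$ that is coarse as an $M$-$P$-bimodule, meaning that it carries a normal left action of $P\op \ovt M$. It is a \emph{$P$-equivalence} if it is also finitely generated as a left Hilbert $(P\op \ovt M)$-module. In that case, the conjugate bimodule $\overline{H}$ is a $P\op$-equivalence between $N$ and $M$. The algebras $M$ and $N$ are \emph{W$^*$-correlated} if for some $P$, there is a $P$-equivalence on which both act faithfully. By \cite[Proposition 4.6]{DV25}, our standing assumptions on $P$ are no restriction.

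We freely replace $P$ by a matrix algebra over $P$, and $H$ by the corresponding multiple. This does not affect any of the intertwining relations below, and it allows us to describe $H$ by a $*$-homomorphism $\al : M \to p(P \ovt N)p$. Note that every right finite $M_0$-$(P \ovt N_0)$-subbimodule of a $P$-embedding is a $P$-embedding of $M_0$ into $N_0$.

A tracial von Neumann algebra $N$ is \emph{stably solid} if for all $P$, every subalgebra $R \subset p(P \ovt N)p$ with $R \not\prec P \ot 1$ has a relative commutant that is amenable relative to $P \ot 1$. The free group factors are stably solid, and by \cite{PV14}, so are the von Neumann algebras of hyperbolic groups (see \cite[Section 3]{DV25}). We collect the results on $P$-embeddings that we need.

\begin{proposition}\label{prop.known}
\begin{enumerate}
\item (\cite[Lemma 5.2]{BV22}) If $\al$ is a $P_1$-equivalence between $N_1$ and $N_2$, and $\be$ is a $P_2$-equivalence between $N_2$ and $N_3$, then $(\id \ot \be) \circ \al$ is a $(P_1 \ovt P_2)$-equivalence between $N_1$ and $N_3$.
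\item (\cite[Proposition 2.8(iv),(v)]{DV25}) Let $\al$ be a nonzero $P$-embedding of a nonamenable II$_1$ factor $M$ into $N$. Then $\al(M) \not\prec P \ot 1$, and $\al(M)$ is not amenable relative to $P \ot 1$. So if $N$ is stably solid, then $\al(M)' \cap p(P \ovt N)p \prec P \ot 1$.
\item (\cite[Lemma 5.2]{DV25}) Let $M_1,\ldots,M_n$ and $N_1,\ldots,N_m$ be nonamenable, stably solid II$_1$ factors with $n \geq m$. If $\al$ is a nonzero $P$-embedding of $M_1 \ovt \cdots \ovt M_n$ into $N_1 \ovt \cdots \ovt N_m$, then $n=m$, and for every $i$, there is an $l$ with $\al(M_i) \prec P \ovt N_l$.
\item (\cite[Proposition 2.8(iii)]{DV25}) If $R_1,R_2 \subset p(P \ovt N)p$ commute and $R_k \prec^f 1 \ot N$ for $k=1,2$, then $R_1 \vee R_2 \prec^f 1 \ot N$.
\item (\cite[Proposition 4.10(i)]{DV25}) If $\al$ is a faithful $P$-equivalence between $M$ and $N$, and $\al(M) \prec^f P \ovt N_0$ for a subalgebra $N_0 \subset N$, then $N \prec N_0$ inside $N$.
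\end{enumerate}
\end{proposition}

\subsection{Amalgamated free products and free independence}

\begin{theorem}[{\cite[Theorems 1.1 and 4.3]{IPP08}, see also \cite[Theorem 5.4]{PV10}}]\label{thm.IPP}
Let $R = R_1 *_D R_2$ be a tracial amalgamated free product, and let $N \subset pRp$ be generated by a unitary representation of a property (T) group. Then $N \prec R_1$ or $N \prec R_2$. If $N \not\prec D$, the same conclusion holds for the von Neumann algebra generated by the normalizer of $N$ in $pRp$.
\end{theorem}

The next statement is a special case of \cite[Theorem 0.1]{Pop14}. It is obtained by representing a Haar unitary in $N^\omega$ that is free from $R \ominus \cC$ relative to $\cC$, and passing to a subsequence.

\begin{theorem}[Popa]\label{thm.free}
Let $N \subset R$ be II$_1$ factors such that $\cC = N' \cap R$ is finite dimensional. There are unitaries $u_m \in N$ such that
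$$\lim_m \tau(u_m^{k_1} z_1 u_m^{k_2} z_2 \cdots u_m^{k_r} z_r) = 0$$
whenever $r \geq 1$, $k_s \in \Z \setminus \{0\}$, $z_s \in R$, and $E_\cC(z_s) = 0$ for all $s < r$.
\end{theorem}

\subsection{\boldmath The group $\Gamma$}\label{sec.Gamma}

For the rest of the paper, we fix an infinite torsion free hyperbolic group $\Gamma$ with property (T), for instance a torsion free cocompact lattice in $\mathrm{Sp}(2,1)$. Centralizers of nontrivial elements of $\Gamma$ are cyclic. By \cite[Theorem C]{Kap99}, $\Gamma$ has a malnormal subgroup $\F = \langle a,b \rangle$ that is free of rank two. Put
$$a_n = b^n a b^{-n} \quad (n \in \Z) \; , \qquad G = \langle a_n \mid n \in \Z \rangle \; , \qquad G_0 = \langle a_n \mid n \text{ even} \rangle \; .$$
Then $G$ is normal in $\F$ and freely generated by the $a_n$.

We write $A = L(\Gamma)$, with canonical unitaries $\lambda_g$, and $Q = A \ovt A \ovt A$. In a tensor power of $A$, we denote by $A_i$ the $i$-th factor and by $\Ah_i$ the tensor product of the others.

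\begin{lemma}\label{lem.T}
\begin{enumerate}
\item Every nonzero right finite $A$-$A$-bimodule has an irreducible subbimodule. Up to isomorphism, there are only countably many irreducible right finite $A$-$A$-bimodules.
\item Let $\be : A \to e(P \ovt A)e$ be a normal unital $*$-homomorphism and let $Z \subset P$ be abelian. If $\be(A) \prec Z \ovt A$, then $\be(A) \prec 1 \ot A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Proposition \ref{prop.known}(ii) with $P = \C$, the endomorphism algebra of such a bimodule has a minimal projection. For the second statement, we use Connes's separability argument. Describe right finite bimodules by $*$-homomorphisms $\theta : A \to B(\ell^2) \ovt A$ with $\Tr(\theta(1)) < \infty$. Let $S \subset \Gamma$ be a finite Kazhdan set containing $e$, and assign to $\theta$ the point $(\theta(\lambda_s))_{s \in S}$ of the separable space $L^2(B(\ell^2) \ovt A)^S$. If the point of $\theta'$ is close enough to that of $\theta$, then $\theta(1)\theta'(1)$ is nonzero and almost invariant under $\xi \mapsto \theta(\lambda_s)\xi\theta'(\lambda_s)^*$, $s \in S$. So $\theta$ and $\theta'$ have a nonzero intertwiner, and they are equivalent if both are irreducible. The isomorphism classes of irreducibles thus form disjoint relatively open sets in a separable metric space.

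(ii) Let $\gamma : A \to M_n(\C) \ot Z \ovt A$ describe a nonzero right finite subbimodule. Let $(Z_k)$ be an increasing sequence of finite dimensional subalgebras generating $Z$, and let $E_k$ be the conditional expectation onto $M_n(\C) \ot Z_k \ot A$. The positive definite functions $g \mapsto \|E_k(\gamma(\lambda_g))\|_2^2$ converge pointwise to the constant $\|\gamma(1)\|_2^2$. By property (T), they converge uniformly. So $\gamma(A) \prec Z_k \ot A$ for some $k$, and $Z_k \ot A$ is finitely generated over $A$.
\end{proof}

\section{Embeddings into tensor products}

This section contains the two tools that allow us to remove the algebra $P$. The first one says that a $P$-embedding of $A$ into itself either essentially avoids $P$, or sends some unitary to a highly entangled element of $P \ovt A$.

Let $Z$ be the center of $P$. For $x = \sum_{g \in \Gamma} x_g \ot \lambda_g$ in the unit ball of $P \ovt A$, define
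$$s(x) = \Bigl( \sum_{g,h \in \Gamma} |E_Z(x_g^* x_h)|^2 \Bigr)^{1/2} \in Z \; .$$
We have $0 \leq s(x) \leq \sum_g E_Z(x_g^* x_g) \leq 1$. When $P$ is a factor, $s(x)^2$ is the sum of the fourth powers of the Schmidt coefficients of the vector $x \in L^2(P) \ot L^2(A)$. For $\eta \in A$, put $x_\eta = (\id \ot \tau)(x(1 \ot \eta^*))$. Expanding $\eta$ in the basis $(\lambda_g)$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq.CS}
E_Z(x_\eta^* x_\eta) \leq \|\eta\|_2^2 \; s(x) \; .
\end{equation}

\begin{proposition}\label{prop.schmidt}
Let $\be : A \to e(P \ovt A)e$ be a $P$-embedding with $\be(A) \not\prec 1 \ot A$. Then the function $u \mapsto \|s(\be(u))\|_2$ is continuous on $\cU(A)$ and its infimum is $0$.
\end{proposition}

\begin{proof}
Let $P \ovt_Z P$ be the tracial von Neumann algebra generated by two commuting copies $P^{(1)},P^{(2)}$ of $P$ with common center $Z$, with $\tau(c^{(1)} d^{(2)}) = \tau(E_Z(c)E_Z(d))$. Put $R = (P \ovt_Z P) \ovt A \ovt A$. For $x \in P \ovt A$ and $k,l \in \{1,2\}$, let $x_{kl} \in R$ be the copy of $x$ that uses $P^{(k)}$ and the $l$-th copy of $A$. Then $x_{11}$ commutes with $y_{22}$, and $x_{12}$ commutes with $y_{21}$. Comparing Fourier coefficients gives
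$$\tau\bigl(x_{12} x_{21} (x_{11} x_{22})^*\bigr) = \sum_{g,h} \tau\bigl(E_Z(x_g^* x_h) E_Z(x_h^* x_g)\bigr) = \|s(x)\|_2^2 \; .$$
This proves the continuity.

Assume that $\|s(\be(u))\|_2^2 \geq \delta > 0$ for all $u \in \cU(A)$. The maps $U(u) = \be(u)_{12}\be(u)_{21}$ and $V(u) = \be(u)_{11}\be(u)_{22}$ are multiplicative. Let $v \in R$ be the element of minimal $2$-norm in the closed convex hull of $\{U(u)V(u)^* \mid u \in \cU(A)\}$. Then $\tau(v) \geq \delta$, $U(1)v = v = vV(1)$, and $U(u)v = vV(u)$ for all $u \in \cU(A)$. We take $u = \exp(itx)$ with $x = x^*$ and differentiate at $t=0$. By linearity, we obtain
\begin{equation}\label{eq.linear}
\be(x)_{12} \, v = v \, \be(x)_{11} + v \, \be(x)_{22} - \be(x)_{21} \, v \quad\text{for all } x \in A \; .
\end{equation}

By Proposition \ref{prop.known}(ii) and Lemma \ref{lem.T}(ii), $\be(A) \not\prec P \ot 1$ and $\be(A) \not\prec Z \ovt A$. Choose unitaries $u_m \in A$ that satisfy Popa's criterion for both subalgebras. Put
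$$R_1 = (P \ovt_Z P) \ovt A \ot 1 \quad\text{and}\quad R_2 = P^{(2)} \ovt A \ovt A \; .$$
The algebra $R$ is densely spanned by $R_1 \cdot (1 \ot 1 \ot A)$ and by $R_2 \cdot P^{(1)}$. On the copy $(P \ovt A)_{12}$, the expectations $E_{R_1}$ and $E_{R_2}$ restrict to $E_{P \ot 1}$ and $E_{Z \ovt A}$. Therefore,
$$\|E_{R_k}(y \, \be(u_m)_{12} \, y')\|_2 \to 0 \quad\text{for all } y,y' \in R \text{ and } k = 1,2 \; .$$
Since $\be(u_m)_{11}, \be(u_m)_{21} \in R_1$ and $\be(u_m)_{22} \in R_2$, the vector $\be(u_m)_{12} v$ is as\-ymp\-tot\-i\-cal\-ly orthogonal to each of the three terms on the right hand side of \eqref{eq.linear} with $x = u_m$. So $\|v\|_2^2 = \|\be(u_m)_{12} v\|_2^2 \to 0$, contradicting $\tau(v) \geq \delta$.
\end{proof}

The second tool sharpens Proposition \ref{prop.known}(iii): different tensor factors can be made to use commuting parts of $P$.

\begin{proposition}\label{prop.split}
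Let $n \geq 2$, let $\cL$ be a nonzero $P$-embedding of $A^{\ovt n}$ into itself, and let $1 \leq i \leq n$. After replacing $P$ by a matrix algebra over $P$, there are an index $l$, commuting subalgebras $P_1,P_2 \subset P$ and normal, not necessarily unital, $*$-homomorphisms
$$\al_1 : A_i \to P_1 \ovt A_l \quad\text{and}\quad \al_2 : \Ah_i \to P_2 \ovt \Ah_l$$
with the following properties.
\begin{enumerate}
\item The map $x \ot y \mapsto \al_1(x)\al_2(y)$ describes a nonzero subbimodule of $\cL$.
\item The $A_i$-$(P \ovt A_l)$-bimodule given by $\al_1$ is contained in a multiple of $\cL$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cL$ be given by $\al$. By Proposition \ref{prop.known}(iii), $\al(A_i) \prec P \ovt A_l$ for some $l$. Take $\theta$ and $v$ as in Lemma \ref{lem.bimod}(iii). Since $vv^*$ is central in the relative commutant of $\al(A_i)$, it commutes with $\al(A^{\ovt n})$. We replace $\al$ by $v^*\al(\,\cdot\,)v$ and absorb the matrices into $P$. We then have $\theta : A_i \to q(P \ovt A_l)q$ and a nonzero projection $p = \al(1) \leq q$ such that $\al(x) = \theta(x)p = p\theta(x)$ for all $x \in A_i$. Also, $\theta$ is contained in a multiple of $\cL$, so that it is a $P$-embedding.

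Put $\cC = \theta(A_i)' \cap q(P \ovt A_l)q$. Then $\al(\Ah_i) \subset \cC \ovt \Ah_l$. Cutting $\theta$ by the central support of $p$ in $\cC \ovt \Ah_l$, we may assume that this central support is $q$. By Proposition \ref{prop.known}(ii), $\cC \prec P \ot 1$ inside $P \ovt A_l$. Lemma \ref{lem.bimod}(iii) gives $\psi : \cC \to M_m(\C) \ot P$ and a partial isometry $w$ over $P \ovt A_l$ such that $cw = w(\psi(c) \ot 1)$ for all $c \in \cC$, and such that $z = ww^*$ is a nonzero central projection of $\cC' \cap q(P \ovt A_l)q$. The latter algebra contains $\theta(A_i)$. So $z$ lies in the center of $\cC$, and $zp \neq 0$.

Define $P_2 = \psi(\cC) + \C 1$, $P_1 = P_2' \cap (M_m(\C) \ot P)$, and
$$\al_1(x) = w^*\theta(x)w \; , \qquad \al_2(y) = (\psi \ot \id)(\al(y)) \; .$$
Since $\theta(x)$ commutes with $\cC$, we have $\al_1(x) \in P_1 \ovt A_l$. Finally, $w^*\al(x \ot y)w = \al_1(x)\al_2(y)$, and $\al_1$ is equivalent to $\theta(\,\cdot\,)z$.
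\end{proof}

Given irreducible right finite $A$-$A$-bimodules $K_1,K_2,K_3$ and a permutation $\pi \in S_3$, we let $K(K_1,K_2,K_3,\pi)$ be the $Q$-$Q$-bimodule $K_1 \ot K_2 \ot K_3$ in which $A_k$ acts on the left of $K_k$ and $A_{\pi(k)}$ acts on the right of $K_k$. We call these bimodules \emph{elementary}. By Lemma \ref{lem.T}(i), there are countably many of them up to isomorphism.

\begin{corollary}\label{cor.elementary}
Every nonzero right finite $Q$-$Q$-bimodule contains an elementary one.
\end{corollary}

\begin{proof}
We use Proposition \ref{prop.split} with $P = \C$. Then $P_1$ and $P_2$ are commuting subalgebras of some $M_m(\C)$, and $\C^m$ is a direct sum of tensor products of a $P_1$-module and a $P_2$-module. So a nonzero right finite bimodule over $A^{\ovt n}$ contains a tensor product of a nonzero right finite $A_1$-$A_l$-bimodule and a nonzero right finite $\Ah_1$-$\Ah_l$-bimodule. Apply this for $n=3$, then for $n=2$, and use Lemma \ref{lem.T}(i).
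\end{proof}

\section{Three subfactors in generic position}

Let $\rho_1,\rho_2,\rho_3 : G \to \cU(A)$ be group homomorphisms. For $g \in G$, define unitaries in $Q$ by
$$w_1(g) = \rho_1(g) \ot \lambda_g \ot \lambda_g \; , \quad w_2(g) = \lambda_g \ot \rho_2(g) \ot \lambda_g \; , \quad w_3(g) = \lambda_g \ot \lambda_g \ot \rho_3(g) \; .$$
We denote by $w_{j,l}(g)$ the $l$-th tensor leg of $w_j(g)$. Put $D_i = w_i(G)''$ and $D_i^0 = w_i(G_0)''$. The unitaries $(w_i(g))_{g \in G}$ are orthonormal, so that $D_i \cong L(G)$ is a free group factor. We show that for a generic choice of the $\rho_i$, the subfactors $D_1,D_2,D_3$ leave no room for nontrivial $P$-embeddings of $Q$.

\begin{proposition}\label{prop.generic}
We can choose $\rho_1,\rho_2,\rho_3$ such that the following holds for all $i,j \in \{1,2,3\}$.
\begin{enumerate}[label=(G\arabic*)]
\item The set $\{\rho_i(a_n) \mid n \text{ even}\}$ is $\|\cdot\|_2$-dense in $\cU(A)$.
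\item If $K = K(K_1,K_2,K_3,\pi)$ and $D_i^0 \prec_K D_j$, then $K_i \cong L^2(A)$ and $\pi(i) = i = j$.
\item For $K = L^2(Q \ominus D_i)$, we have $D_i^0 \not\prec_K D_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
The triples $(\rho_1,\rho_2,\rho_3)$ form the Polish space $X = \cU(A)^{\{1,2,3\} \times \Z}$, with coordinates $\rho_i(a_n)$. Property (G1) holds on a dense $G_\delta$ set. We show that (G2) and (G3) follow from countably many conditions of the form ``there is an even $n$ with $f_n < \varepsilon$''. In each case, the functions $f_n$ are continuous on $X$, and for all large $n$, we can make $f_n$ arbitrarily small by changing only the coordinate $u = \rho_i(a_n)$. Each condition is then open and dense, and the Baire category theorem concludes the proof.

\medskip\noindent
{\bf Property (G2).} Fix $i$, $j$ and an elementary bimodule for which the conclusion of (G2) fails. Let $K_k$ be given by $\theta_k : A \to p_k (M_d(\C) \ot A) p_k$, and fix a countable total subset of $p_k(\C^d \ot A)$. For $x_k,y_k$ in these subsets, put
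$$z_{\pi(i)} = x_i^* \theta_i(u) y_i \quad\text{and}\quad z_{\pi(k)} = x_k^* \theta_k(\lambda_{a_n}) y_k \quad\text{for } k \neq i \; .$$
By Popa's criterion, applied with the unitaries $w_i(a_n)$, it suffices to let $f_n$ be any finite sum of expressions
\begin{equation}\label{eq.fn}
\|E_{D_j}(z_1 \ot z_2 \ot z_3)\|_2^2 = \sum_{h \in G} \; \prod_{l=1}^3 |\tau(z_l \, w_{j,l}(h)^*)|^2 \; .
\end{equation}
Choose $l \notin \{\pi(i),j\}$. The $h$-th term of \eqref{eq.fn} is at most a constant times $|\tau(z_l \lambda_h^*)|^2$. This bound is summable and does not depend on the point of $X$. So $f_n$ is continuous. By dominated convergence, it remains to find values $u_m$ of $u$ along which
\begin{equation}\label{eq.goal}
\tau\bigl(x_i^* \theta_i(u) y_i \, w_{j,\pi(i)}(h)^*\bigr) \to 0 \quad\text{for all } h \in G \text{ and all } x_i,y_i \; .
\end{equation}
Unless $\pi(i) = i = j$, the unitary $w_{j,\pi(i)}(h)$ does not depend on $u$, and any sequence of unitaries tending weakly to $0$ will do.

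Assume that $\pi(i) = i = j$, so that $K_i \not\cong L^2(A)$. Put $R = (1 \oplus p_i)(M_{1+d}(\C) \ot A)(1 \oplus p_i)$ and define $\iota : A \to R$ by $\iota(c) = c \oplus \theta_i(c)$. Then $\cC = \iota(A)' \cap R = \C 1 \oplus \C p_i$. Let $u_m \in \cU(A)$ be given by Theorem \ref{thm.free} for the inclusion $\iota(A) \subset R$. The element $\rho_i(h)^*$ is a linear combination, with coefficients independent of $u$, of words $c_0 u^{k_1} c_1 \cdots u^{k_r} c_r$, where $r \geq 0$, $k_s \neq 0$, and the fixed elements $c_s \in A$ have trace zero for $0 < s < r$. View $x_i$ and $y_i$ as off-diagonal elements of $R$. For $r \geq 1$, the contribution of such a word to \eqref{eq.goal} is a multiple of the trace of
$$\iota(u) \cdot y_i\iota(c_0) \cdot \iota(u)^{k_1} \iota(c_1) \cdots \iota(u)^{k_r} \cdot \iota(c_r)x_i^* \; .$$
The elements $y_i\iota(c_0),\iota(c_1),\ldots,\iota(c_{r-1})$ are orthogonal to $\cC$, so this trace tends to $0$. For $r=0$, we get the trace of $\iota(u) \cdot y_i\iota(c_0)x_i^*$, which tends to $0$ as well.

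\medskip\noindent
{\bf Property (G3).} By symmetry, take $i=1$ and drop the index. It suffices to find unitaries $v_m \in D^0$ with $\|E_D(xv_my) - E_D(x)v_mE_D(y)\|_2 \to 0$ for all $x,y \in Q$. So we let $f_n$ be any finite sum of the continuous functions
\begin{equation}\label{eq.fn2}
\|E_D(x \, w(a_n) \, y) - E_D(x) \, w(a_n) \, E_D(y)\|_2 \; ,
\end{equation}
where $x = x_1 \ot \lambda_s \ot \lambda_{s'}$, $y = y_1 \ot \lambda_t \ot \lambda_{t'}$ and $x_1,y_1 \in \lambda(\Gamma)$. Both terms in \eqref{eq.fn2} vanish unless
\begin{equation}\label{eq.sat}
s a_n t = s' a_n t' \in G \; .
\end{equation}
We may therefore assume that \eqref{eq.sat} holds for infinitely many $n$. Then $s^{-1}s'$ commutes with $a_n a_m^{-1}$ for all $n,m$ in an infinite set. These elements generate a nonabelian group, so that $s = s'$ and $t = t'$. Also, $s a_n a_m^{-1} s^{-1} \in \F$. By malnormality, $s \in \F$, and then $t \in \F$ and $st \in G$. Write $s = s_0 b^k$ and $t = b^{-k}t_0$ with $s_0,t_0 \in G$. With $h = s_0 a_{n+k} t_0$, we have
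$$E_D(x \, w(a_n) \, y) = \tau(x_1 u y_1 \rho(h)^*) \, w(h) \; .$$
Take $n$ so large that $a_n$ does not occur in $s_0$ or $t_0$, and let $u$ run through the sequence given by Theorem \ref{thm.free} for $N = R = A$. If $k \neq 0$, then $E_D(x) = 0$, and $\rho(h)$ does not depend on $u$, so that \eqref{eq.fn2} tends to $0$. If $k = 0$, then
$$\tau(x_1 u y_1 \rho(t)^* u^* \rho(s)^*) \to \tau(x_1\rho(s)^*) \, \tau(y_1\rho(t)^*) \; ,$$
while $E_D(x) = \tau(x_1\rho(s)^*)w(s)$ and $E_D(y) = \tau(y_1\rho(t)^*)w(t)$. Again, \eqref{eq.fn2} tends to $0$.
\end{proof}

From now on, we fix $\rho_1,\rho_2,\rho_3$ as in Proposition \ref{prop.generic}. We identify $Q$ with $1 \ot Q \subset P \ovt Q$.

\begin{theorem}\label{thm.core}
Let $\cL$ be a nonzero $P$-embedding of $Q$ into $Q$. Assume that for every nonzero subbimodule $\cL_0 \subset \cL$ and every $i$, there is a $j$ such that $D_i \prec_{\cL_0} P \ovt D_j$. Then $\cL$ contains a nonzero $Q$-central vector.
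\end{theorem}

\begin{proof}
{\bf\boldmath Part 1. We have $A_i \prec_{\cL_0} 1 \ot Q$ for every $i$ and every nonzero subbimodule $\cL_0$.}

Assume that this fails for some $i$ and $\cL_0$. Apply Proposition \ref{prop.split} to $\cL_0$, and write $\al(x \ot y) = \al_1(x)\al_2(y)$. By Proposition \ref{prop.split}(ii), $\al_1$ is a $P_1$-embedding and $\al_1(A_i) \not\prec 1 \ot A_l$. Let $Z$ be the center of $P_1$ and define $s(\,\cdot\,)$ on $P_1 \ovt A_l$ as before. By Proposition \ref{prop.schmidt} and (G1), there are $g_m \in G$ such that $s_m = s(\al_1(\rho_i(g_m))) \in Z$ satisfies $\|s_m\|_2 \to 0$.

Fix $j$. Write $w_j(h) = c_h \ot d_h \in A_l \ovt \Ah_l$. The unitaries $(d_h)_{h \in G}$ are orthonormal, because at least one of the two legs of $d_h$ equals $\lambda_h$. This is the reason for using three tensor factors. Let $x = x_1 \ot x_2$ and $y = y_1 \ot y_2$ be tensor products of contractions in $A_l \ovt \Ah_l$. Then
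$$E_{P \ovt D_j}\bigl(x \, \al(w_i(g_m)) \, y\bigr) = \sum_{h \in G} p_h q_h \ot w_j(h) \; ,$$
where
\begin{align*}
p_h &= (\id \ot \tau)\bigl(\al_1(\rho_i(g_m)) \, (1 \ot y_1 c_h^* x_1)\bigr) \in P_1 \; , \\
q_h &= (\id \ot \tau)\bigl((1 \ot x_2) \, \al_2(\lambda_{g_m} \ot \lambda_{g_m}) \, (1 \ot y_2 d_h^*)\bigr) \in P_2 \; .
\end{align*}
By \eqref{eq.CS}, $E_Z(p_h^*p_h) \leq s_m$. By Bessel's inequality, $\sum_h q_h q_h^* \leq 1$. Since $P_2$ commutes with $P_1$, we have $E_{P_1}(q_hq_h^*) \in Z$. Therefore,
$$\bigl\|E_{P \ovt D_j}\bigl(x \, \al(w_i(g_m)) \, y\bigr)\bigr\|_2^2 = \sum_h \tau\bigl(E_Z(p_h^*p_h) \, E_{P_1}(q_hq_h^*)\bigr) \leq \tau(s_m) \to 0 \; .$$
By Popa's criterion, $\al(D_i) \not\prec P \ovt D_j$. This holds for all $j$ and contradicts our assumption, since $\al$ describes a nonzero subbimodule of $\cL$.

\medskip\noindent
{\bf End of the proof.} Let $\cL$ now be given by $\al$. The largest projection $z$ in the relative commutant of $\al(A_i)$ with $\al(A_i)z \prec^f 1 \ot Q$ commutes with the normalizer of $\al(A_i)$, and hence with $\al(Q)$. So Part 1 implies that $\al(A_i) \prec^f 1 \ot Q$ for all $i$. By Proposition \ref{prop.known}(iv), $\al(Q) \prec 1 \ot Q$. By Corollary \ref{cor.elementary}, $\cL$ contains an elementary $Q$-$Q$-subbimodule $K = K(K_1,K_2,K_3,\pi)$.

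By Lemma \ref{lem.bimod}(ii), the subbimodule $\cL_0 = [K(P \ovt Q)]$ embeds into $K \ot_Q L^2(P \ovt Q)$, which equals $K \ot_{D_j} L^2(P \ovt D_j)$ as a $D_i$-$(P \ovt D_j)$-bimodule. By our assumption and Lemma \ref{lem.bimod}(i), for every $i$, there is a $j$ with $D_i \prec_K D_j$. By (G2), $K_i \cong L^2(A)$ and $\pi(i) = i$ for all $i$. So $K \cong L^2(Q)$.
\end{proof}

\section{\boldmath W$^*$-correlations of amalgamated free products}

We now build II$_1$ factors whose W$^*$-correlations are forced to respect $Q$ and the subfactors $D_i$. Write $T = L(\Gamma^4) = A^{\ovt 4}$.

\begin{definition}
Let $C_0$ be any tracial von Neumann algebra and put $C = C_0 \ovt T$. We call a trace preserving action $\si$ of $G$ on $C$ \emph{admissible} if it globally preserves $1 \ot T$ and $G_0$ acts trivially. Given such an action, let $B_1,B_2,B_3$ be copies of $C \rtimes_\si G$, and let $C_i \subset B_i$ be the copy of $C$. We identify $L(G) \subset B_i$ with $D_i$ by sending the canonical unitary of $g$ to $w_i(g)$. We define
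$$M_0 = Q \; , \qquad M_k = M_{k-1} *_{D_k} B_k \quad (k=1,2,3) \; , \qquad M(\si) = M_3 \; .$$
\end{definition}

Every countable group is a quotient of $G$ by a normal subgroup containing $G_0$, so that the condition on $G_0$ is harmless. The factor $T$ only serves to distinguish the $B_i$ from $Q$. The following is our main technical result.

\begin{theorem}\label{thm.main}
Let $\si$ and $\widetilde{\si}$ be admissible actions on $C$ and $\Ct$. Put $M = M(\si)$ and $\Mt = M(\widetilde{\si})$. Let $H$ be a nonzero $P$-equivalence between $M$ and $\Mt$. Then there is a projection $p \in M_n(\C) \ot P$ such that, with $P_0 = p(M_n(\C) \ot P)p$, the bimodule $H$ is given by a unital $*$-homomorphism $\al : M \to P_0 \ovt \Mt$ with the following properties.
\begin{enumerate}
\item $\al(x) = 1 \ot x$ for all $x \in Q$.
\item $\al(C_i) \subset P_0 \ovt \Ct_i$, and $\al \circ \si_g = (\id \ot \widetilde{\si}_g) \circ \al$ on $C_i$ for all $g \in G$.
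\item The map $x \ot d \mapsto \al(x)(d \ot 1)$ extends to a unitary $L^2(M) \ot L^2(P_0) \to L^2(P_0 \ovt \Mt)$.
\end{enumerate}
\end{theorem}

We prepare the proof with two lemmas about $M = M(\si)$. By Proposition \ref{prop.known}(iii),
\begin{equation}\label{eq.noembed}
\text{there is no nonzero $P$-embedding of $T$ into $Q$, of $T$ into $D_l$, or of $Q$ into $D_l$.}
\end{equation}

\begin{lemma}\label{lem.words}
\begin{enumerate}
\item For every $j$, there are $D_l$-$B_j$-bimodules $W_l^j$ such that $L^2(M) \cong \bigoplus_{l=1}^3 L^2(Q) \ot_{D_l} W_l^j$ as $Q$-$B_j$-bimodules. In particular, $Q \not\prec B_j$ inside $M$.
\item The space of $D_i^0$-central vectors in $L^2(M)$ equals $L^2(C_i)$. In particular, $Q' \cap M = \C 1$, and $M$ is a II$_1$ factor.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The space $L^2(M \ominus Q)$ is densely spanned by the reduced words $x_0 b_1 x_1 \cdots b_n x_n$, where $n \geq 1$, $x_r \in Q$, $b_r \in B_{i_r} \ominus D_{i_r}$, and $E_{D_{i_r}}(x_r) = 0$ whenever $i_r = i_{r+1}$. Let $W_l$ be the closed span of the reduced words with $x_0 = 1$ and $i_1 = l$. Put $W_j^j = L^2(D_j) \oplus W_j$, and $W_l^j = W_l$ for $l \neq j$. These spaces are invariant under right multiplication by $B_j$, and they give the required decomposition. The last statement follows from \eqref{eq.noembed} and Lemma \ref{lem.bimod}(i).

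(ii) We have $L^2(M \ominus B_i) \cong L^2(B_i) \ot_{D_i} W$, where
$$W = L^2(M) \ominus W_i^i \cong \bigl(L^2(Q \ominus D_i) \ot_{D_i} W_i^i\bigr) \oplus \bigoplus_{l \neq i} L^2(Q) \ot_{D_l} W_l \; .$$
By (G3), by (G2) for the trivial bimodule, and by Lemma \ref{lem.bimod}(i), $W$ has no nonzero $D_i^0$-central vectors. Since $D_i^0$ commutes with $C_i$, the $D_i^0$-$D_i^0$-bimodule $L^2(B_i) \ot_{D_i} W$ is a multiple of $W$. So all $D_i^0$-central vectors lie in $L^2(B_i)$. Every nontrivial element of $G$ has an infinite $G_0$-conjugacy class, so that they lie in $L^2(C_i)$. Finally, $Q' \cap M \subset C_1 \cap C_2 = \C 1$.
\end{proof}

\begin{lemma}\label{lem.vertex}
\begin{enumerate}
\item If $H$ is a nonzero $P$-embedding of $Q$ into $M$, then $Q \prec_H P \ovt Q$, or $Q \prec_H P \ovt B_j$ for some $j$.
\item Let $\widetilde{\si}$ be any admissible action and $\Bt = \Ct \rtimes_{\widetilde{\si}} G$. If $H$ is a nonzero $P$-embedding of $\Bt$ into $M$, then $\Bt \prec_H P \ovt B_j$ for some $j$.
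\end{enumerate}
\end{lemma}

\begin{proof}
We have $P \ovt M_k = (P \ovt M_{k-1}) *_{P \ovt D_k} (P \ovt B_k)$. For (i), apply Theorem \ref{thm.IPP} to $Q = L(\Gamma^3)$, successively for $k = 3,2,1$. At each step, we either intertwine into $P \ovt B_k$, or find a nonzero subbimodule that is a $P$-embedding into $M_{k-1}$.

For (ii), note that $T = L(\Gamma^4)$ is regular in $\Bt$. By \eqref{eq.noembed}, it never intertwines into $P \ovt D_k$. So we can argue in the same way with the second statement of Theorem \ref{thm.IPP}. Again by \eqref{eq.noembed}, the process cannot end in $M_0 = Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
We denote by $\Bt_j$ the subalgebras of $\Mt$ that correspond to the $B_j$.

\medskip\noindent
{\bf\boldmath Part 1. We have $Q \not\prec_H P \ovt \Bt_j$ for all $j$.}

Fix $j$. Let $\cR$ be the family of all left finitely generated $(P\op \ovt B_k)$-$\Bt_j$-subbimodules of $H$, for $k=1,2,3$. The vectors $x\zeta$, with $x \in M$ and $\zeta \in R \in \cR$, are total in $H$. Indeed, the conjugate of their orthogonal complement is a $P\op$-embedding of $\Bt_j$ into $M$ that does not intertwine into any $P\op \ovt B_k$, so that it is zero by Lemma \ref{lem.vertex}(ii).

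By Lemma \ref{lem.words}(i), take unitaries $u_m \in Q$ such that $\|E_{B_k}(xu_my)\|_2 \to 0$ for all $k$ and all $x,y \in M$. Let $e_R$ be the projection onto $R \in \cR$. We claim that
\begin{equation}\label{eq.eR}
\|e_R(xu_m\xi)\| \to 0 \quad\text{for all } x \in M \text{ and } \xi \in H \; .
\end{equation}
To see this, realize the left $(P\op \ovt M)$-module $H$ as a space of row vectors over $L^2(P\op \ovt M)$. If $(\zeta_r)$ is a finite Pimsner--Popa basis of $R$ over $P\op \ovt B_k$, then
$$\|e_R(xu_m\xi)\|^2 = \sum_r \|E_{P\op \ovt B_k}(x u_m \xi \zeta_r^*)\|_2^2 \; .$$
If $\xi$ has bounded entries, then $\xi\zeta_r^* \in L^2(P\op \ovt M)$, and the sum tends to $0$. Such vectors $\xi$ are dense, so that \eqref{eq.eR} follows.

Every $R \in \cR$ is invariant under the right action of $P \ovt \Bt_j$. So \eqref{eq.eR} implies that
\begin{equation}\label{eq.sup}
\sup \bigl\{ |\langle u_m\xi, \eta c \rangle| \bigm| c \in P \ovt \Bt_j , \; \|c\| \leq 1 \bigr\} \to 0
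\end{equation}
for all $\xi \in H$ and all $\eta$ of the form $x\zeta$. By totality, \eqref{eq.sup} holds for all $\eta \in H$.

Now let $\cL \subset H$ be a right finite $Q$-$(P \ovt \Bt_j)$-subbimodule with finite Pimsner--Popa basis $(\eta_s)$. For each $t$, we have $u_m\eta_t = \sum_s \eta_s c_{s,m}$ for contractions $c_{s,m} \in P \ovt \Bt_j$. By \eqref{eq.sup},
$$\|\eta_t\|^2 = \sum_s \langle u_m\eta_t, \eta_s c_{s,m} \rangle \to 0 \; .$$
So $\cL = \{0\}$.

\medskip\noindent
{\bf\boldmath Part 2. If $\cL \subset H$ is a nonzero right finite $Q$-$(P \ovt Q)$-subbimodule, then for every $i$, there is an $l$ with $D_i \prec_\cL P \ovt D_l$.}

Assume that this fails for $i$. By Lemma \ref{lem.bimod}(ii), $H_1 = [\cL \Mt]$ embeds into $\cL \ot_{P \ovt Q} L^2(P \ovt \Mt)$. By Lemma \ref{lem.words}(i), for every $j$, the latter is a direct sum of $Q$-$(P \ovt \Bt_j)$-bimodules of the form $\cL \ot_{P \ovt D_l} (L^2(P) \ot W_l^j)$. So Lemma \ref{lem.bimod}(i) gives $D_i \not\prec_{H_1} P \ovt \Bt_j$ for all $j$.

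On the other hand, by Lemma \ref{lem.vertex}(ii), the right finite $B_i$-$(P \ovt \Bt_j)$-subbimodules $R \subset H$, for $j=1,2,3$, generate $H$ as a right $\Mt$-module. So the projection onto $H_1$ is nonzero on one of them. The closure of the image of $R$ is then a nonzero right finite $D_i$-$(P \ovt \Bt_j)$-subbimodule of $H_1$. This is a contradiction.

\medskip\noindent
{\bf\boldmath Part 3. The space $H^Q$ of $Q$-central vectors satisfies $[H^Q \Mt] = H = [M H^Q]$.}

The orthogonal complement $H_0$ of $[H^Q\Mt]$ is a $P$-embedding of $Q$ into $\Mt$ without nonzero $Q$-central vectors. Assume that $H_0 \neq \{0\}$. By Lemma \ref{lem.vertex}(i) and Part 1, $H_0$ contains a nonzero right finite $Q$-$(P \ovt Q)$-subbimodule $\cL$. By Part 2, $\cL$ satisfies the hypothesis of Theorem \ref{thm.core}. So $\cL$ contains a nonzero $Q$-central vector, which is absurd. The second equality follows by applying the first one to $\overline{H}$.

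\medskip\noindent
{\bf End of the proof.} For $\xi,\eta \in H^Q$, the inner product $\xi^*\eta \in L^1(P \ovt \Mt)$ commutes with $1 \ot Q$. Since $Q' \cap \Mt = \C 1$, it belongs to $L^1(P) \ot 1$. By Part 3, the map $\xi \ot y \mapsto \xi y$ is thus a $Q$-$(P \ovt \Mt)$-bimodular unitary $H^Q \ot L^2(\Mt) \to H$. Since $H$ is right finite, the center valued dimension of the right $P$-module $H^Q$ is bounded. So $H^Q \cong p(\C^n \ot L^2(P))$ for some $n$ and $p$. The left action of $M$ is then given by $\al : M \to P_0 \ovt \Mt$ satisfying (i).

The algebra $\al(C_i)$ commutes with $\al(D_i^0) = 1 \ot D_i^0$. By Lemma \ref{lem.words}(ii), it lies in $P_0 \ovt \Ct_i$. Since $\al(w_i(g)) = 1 \ot w_i(g)$, we get (ii).

The normal map $(\id \ot \tau) \circ \al : M \to P_0$ is invariant under conjugation by $\cU(Q)$. Because $Q' \cap M = \C 1$, it equals $\tau(\,\cdot\,)1$. So the map in (iii) is an isometry. Its range is a right $P_0$-module, whose projection $e$ belongs to $P_0 \ovt B(L^2(\Mt))$ and satisfies $(1-e)\al(x)(1 \ot e_\C) = 0$ for all $x \in M$. Here $e_\C$ is the projection of $L^2(\Mt)$ onto $\C 1$. In the faithful representation of $P_0 \ovt B(L^2(\Mt))$ on $H = H^Q \ot L^2(\Mt)$, this says that $1-e$ vanishes on $M H^Q$. By Part 3, $e = 1$.
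\end{proof}

\section{\boldmath Superrigidity and classification of W$^*$-correlated factors}

We deduce the results of the introduction by making two choices of the action $\si$. The first one gives Theorem \ref{thm.A}. Let $C_0$ be any II$_1$ factor. Choose a homomorphism $g \mapsto (u_g,v_g)$ from $G$ to $\cU(C_0) \times \cU(T)$ that has dense image and is trivial on $G_0$. Then $\si_g = \Ad(u_g \ot v_g)$ is admissible, and $C_0 \subset M(\si)$.

\begin{theorem}\label{thm.super}
For this action $\si$, the II$_1$ factor $M = M(\si)$ has the following properties.
\begin{enumerate}
\item Every $P$-equivalence between $M$ and itself is given by $x \mapsto p \ot x$, for a projection $p \in M_n(\C) \ot P$.
\item A II$_1$ factor $N$ is W$^*$-correlated to $M$ if and only if $N \cong M^t$ for some $t > 0$. The number $t$ is unique.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Take $\al$ as in Theorem \ref{thm.main}. Fix $i$ and identify $C_i$ with $C = C_0 \ovt T$. It suffices to prove that $\al(x) = 1 \ot x$ for all $x \in C$. By density and continuity,
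$$\al(uxu^*) = (1 \ot u)\al(x)(1 \ot u^*) \quad\text{for all } x \in C \text{ and } u \in \cU(C_0) \cup \cU(T) \; .$$
Let $R$ be one of the factors $C_0$, $T$, and let $f \in R$ be a projection of trace $1/3$. Then $\al(f)$ commutes with the other factor and with $R \cap \{f\}'$. So $\al(f) = p_1 \ot f + p_2 \ot (1-f)$ for projections $p_1,p_2 \in P_0$. All such $f$ are unitarily conjugate in $R$, so that $p_1$ and $p_2$ do not depend on $f$. Summing over three such projections with sum $1$, we find $p_1 + 2p_2 = 1$. So $p_2 = 0$ and $\al(f) = 1 \ot f$. Since these projections generate $R$, (i) follows.

(ii) Amplifications of $M$ are W$^*$-correlated to $M$, with $P = \C$. Conversely, let $H$ be a nonzero $P$-equivalence between $M$ and $N$. Describe $H$ and $\overline{H}$ by $\al : M \to P \ovt N$ and $\be : N \to P\op \ovt M$. By Proposition \ref{prop.known}(i) and by (i), the composition $\gamma = (\id \ot \be) \circ \al$ satisfies $\gamma(M) \prec 1 \ot P\op \ovt M$. Since
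$$E_{1 \ot P\op \ovt M}(c \, \gamma(u) \, d) = \be\bigl(E_{1 \ot N}(c \, \al(u) \, d)\bigr) \quad\text{for all } c,d \in P , \; u \in M \; ,$$
Popa's criterion gives $\al(M) \prec 1 \ot N$. So $H$ contains a nonzero right finite $M$-$N$-subbimodule $K$.

By Lemma \ref{lem.bimod}(ii), $[KP] \cong r(L^2(P) \ot K)$ for a nonzero projection $r \in P \ovt \End_{M\text{-}N}(K)$. Let $\Tr$ be the canonical semifinite trace on the commutant of the left $M$-action on $K$. Since $[KP] \subset H$ is finitely generated over $P\op \ovt M$, we have $(\tau \ot \Tr)(r) < \infty$. So $(\tau \ot \id)(r)$ has a nonzero spectral projection of finite trace. This projection defines a finite index $M$-$N$-subbimodule of $K$. Let $K_0$ be an irreducible summand of it.

The bimodule $K_0 \ot_N \overline{K_0}$ is a $\C$-equivalence between $M$ and itself. By (i), it is a multiple of $L^2(M)$, and by Frobenius reciprocity, the multiplicity is $1$. So $K_0$ has index $1$, which means that $N$ is an amplification of $M$. Finally, an isomorphism $M \cong M^t$ gives an irreducible finite index $M$-$M$-bimodule of dimension $t$. By (i), $t = 1$.
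\end{proof}

\begin{corollary}\label{cor.nongroup}
Let $M$ be a II$_1$ factor satisfying property (i) of Theorem \ref{thm.super}. Let $N = N_0 \rtimes \Lambda$ be the crossed product by a trace preserving cocycle action of an infinite group $\Lambda$ on a tracial von Neumann algebra $N_0$. Then $M$ is not W$^*$-correlated to $N$. In particular, $M$ is not W$^*$-correlated to any group von Neumann algebra.
\end{corollary}

\begin{proof}
Let $u_g \in N$ be the canonical unitaries. Define $\Delta : N \to L(\Lambda) \ovt N$ by $\Delta(xu_g) = \lambda_g \ot xu_g$ for $x \in N_0$ and $g \in \Lambda$. The vector $1 \in L^2(L(\Lambda) \ovt N)$ is cyclic for the commuting actions of $\Delta(N)$ on the left and $L(\Lambda) \ot 1$ on the right, and it implements the product trace. So $\Delta$ is an $L(\Lambda)$-equivalence between $N$ and itself.

Assume that $\al : M \to P \ovt N$ is a faithful $P$-equivalence, and let $\be : N \to P\op \ovt M$ describe its conjugate. Let $q$ be a nonzero projection in the relative commutant of $\al(M)$. By Proposition \ref{prop.known}(i),
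$$\gamma : M \to P \ovt L(\Lambda) \ovt P\op \ovt M \; , \qquad \gamma(x) = (\id \ot \id \ot \be)(\id \ot \Delta)(\al(x)q)$$
is a nonzero equivalence between $M$ and itself. It is therefore trivial. In particular, $\gamma(M) \prec R$, where $R = P \ot 1 \ot P\op \ovt M$.

For $u \in \cU(M)$, write $\al(u)q = \sum_g y_g (1 \ot u_g)$ with $y_g \in P \ovt N_0$. For $s,t \in \Lambda$, we have
$$E_R(\lambda_s \gamma(u) \lambda_t) = (\id \ot \be)(y_g(1 \ot u_g)) \quad\text{with } g = s^{-1}t^{-1} \; .$$
So there is no sequence in $\cU(M)$ along which all $\|y_g\|_2$ tend to $0$. This means that $\al(M)q \prec P \ovt N_0$. Since $q$ was arbitrary, Proposition \ref{prop.known}(v) gives $N \prec N_0$ inside $N$. This is impossible, because $\Lambda$ is infinite.

Taking $N_0 = \C$ covers the von Neumann algebras of infinite groups. A finite dimensional algebra $N$ is excluded as well, because a diffuse algebra has no $P$-embedding into it, by \cite[Proposition 2.8(iv)]{DV25}.
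\end{proof}

We turn to Theorem \ref{thm.C}. Let $S_\infty$ be the group of finitely supported permutations of $\N$. Fix a surjective homomorphism $G \to S_\infty \times \Gamma^4$ that is trivial on $G_0$. Given a tracial von Neumann algebra $(N,\tau)$, let $S_\infty$ act on $C_0 = (N,\tau)^{\ovt \N}$ by permuting the tensor factors, and let $\Gamma^4$ act on $T = L(\Gamma^4)$ by conjugation. This defines an admissible action $\si_N$, and we put
$$\cM(N) = M(\si_N) \; .$$
Trace preserving embeddings $N \to \Nt$ induce embeddings $\cM(N) \to \cM(\Nt)$ in a functorial way. So Theorem \ref{thm.C} follows from the next result.

\begin{theorem}\label{thm.functor}
If $\cM(N)$ and $\cM(\Nt)$ are W$^*$-correlated, there is a trace preserving isomorphism $N \cong \Nt$.
\end{theorem}

\begin{proof}
Put $M = \cM(N)$ and $\Mt = \cM(\Nt)$, and take $\al : M \to P_0 \ovt \Mt$ as in Theorem \ref{thm.main}. For $k \in \N$, let $N^{(k)} \subset C_1$ be the $k$-th copy of $N$, and let $G^{(k)} < G$ be the preimage of $\mathrm{Stab}(k) \times \Gamma^4$. Then $G_0 < G^{(k)}$. By Lemma \ref{lem.words}(ii), the vectors in $L^2(M)$ that commute with $w_1(G^{(k)})$ are the $G^{(k)}$-invariant vectors in $L^2(C_1)$, and these form the space $L^2(N^{(k)})$. The same holds in $\Mt$.

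The unitary in Theorem \ref{thm.main}(iii) intertwines the conjugation actions of $\cU(Q)$. It thus restricts to a unitary
\begin{equation}\label{eq.restrict}
L^2(N^{(k)}) \ot L^2(P_0) \to L^2(P_0 \ovt \Nt^{(k)}) \; .
\end{equation}
In particular, $\al(N^{(k)}) \subset P_0 \ovt \Nt^{(k)}$. By Theorem \ref{thm.main}(ii), the restriction of $\al$ to $N^{(k)}$ is the same $*$-homomorphism $\al_0 : N \to P_0 \ovt \Nt$ for all $k$.

Since $\al(N^{(1)})$ commutes with $\al(N^{(2)})$, the slices $(\id \ot \omega)\al_0(x)$, with $x \in N$ and $\omega \in \Nt_*$, all commute with each other. They generate an abelian von Neumann subalgebra $Z \subset P_0$, and $\al_0(N) \subset Z \ovt \Nt$. By \eqref{eq.restrict}, the formula $z \ot x \mapsto (z \ot 1)\al_0(x)$ defines a trace preserving $*$-homomorphism $Z \ovt N \to Z \ovt \Nt$. Applying $E_Z \ot \id$ to the total set $\al_0(N)(P_0 \ot 1)$ of $L^2(P_0 \ovt \Nt)$ shows that it is surjective.

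We have found a trace preserving isomorphism $Z \ovt N \cong Z \ovt \Nt$ that is the identity on $Z$. It disintegrates over the spectrum of $Z$ into trace preserving isomorphisms $N \cong \Nt$ (see \cite[Section IV.8]{Tak79}).
\end{proof}

\end{document}
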